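\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\id}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Sharp bounds for pairs of spectral projections]{Sharp bounds for Fredholm determinants and differences of spectral projections}
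\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ and $B$ be self-adjoint operators such that $B-A$ is non-negative and trace class. Let $\xi$ be their spectral shift function, and let $I$ be a finite union of intervals whose endpoints are not eigenvalues. We prove
$$
-\ln\det\big(\id-\id_I(A)\id_{\R\setminus I}(B)\id_I(A)\big)\le\sum_{n\ge1}\int_I\dd x\int_{\R\setminus I}\dd y\,\frac{\xi^{(n)}(x)\xi^{(n)}(y)}{(y-x)^2},
$$
where $\xi^{(n)}=\min\{1,(\xi-n+1)_+\}$. When the right-hand side is finite, we also prove a lower bound that depends on the rank of $B-A$. Both bounds are sharp, and no spectral gap is required. For rank one they coincide, which extends a formula of Gebert to energies inside the spectrum. We also solve the subspace perturbation problem: a bounded perturbation $V$ with $\|V\|<\delta/2$ rotates a spectral subspace with separation $\delta$ by an angle of at most $\pi\|V\|/(2\delta)$, and this is optimal.
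\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the determinant
\begin{equation}\label{eq:det}
\det\big(\id-\id_I(A)\id_{I^c}(B)\id_I(A)\big),
\end{equation}
where $A$ and $B$ are self-adjoint operators, $I$ is a finite union of intervals and $I^c=\R\setminus I$. It measures the overlap of the spectral subspaces of $A$ and $B$ belonging to $I$. Gebert \cite[Thm.~2.1]{G} expressed it through the spectral shift function $\xi$ of the pair:
\begin{equation}\label{eq:gebert}
-\ln\det\big(\id-\id_I(A)\id_{I^c}(B)\id_I(A)\big)=\int_I\dd x\int_{I^c}\dd y\,\frac{\xi(x)\xi(y)}{(y-x)^2}.
\end{equation}
He assumed that $B-A\ge0$ has rank one, that $A$ is bounded below, and that $\partial I$ lies in common spectral gaps on which $\xi$ vanishes. He showed that \eqref{eq:gebert} fails for rank two and asked what takes its place for higher rank.

We determine exactly what $\xi$ says about \eqref{eq:det} for non-negative trace-class perturbations of any rank, and we remove the gap and semiboundedness assumptions. The result is easiest to state when $\xi$ is integer valued, as it is for matrices. If $B-A\ge 0$ has rank at most $r$ and the last integral below is finite, then
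\begin{equation}\label{eq:intro}
\begin{split}
\int_I\dd x\int_{I^c}\dd y\,\frac{(\xi(x)+\xi(y)-r)_+}{(y-x)^2}
&\le-\ln\det\big(\id-\id_I(A)\id_{I^c}(B)\id_I(A)\big)\\
&\le\int_I\dd x\int_{I^c}\dd y\,\frac{\min\{\xi(x),\xi(y)\}}{(y-x)^2}.
\end{split}
\end{equation}
The general statement is Theorem~\ref{thm:main}. For $r=1$ it reduces to \eqref{eq:gebert}. For given $r$ and given $\xi$ vanishing on $\partial I$, every value between the two bounds occurs, see Theorem~\ref{thm:sharp}. The proof in \cite{G} evaluates a Cauchy determinant, which is special to rank one. We obtain the upper bound from a variational argument and the lower bound from a duality.

The determinant \eqref{eq:det} describes the overlap of the ground states of two ideal Fermi gases. Its decay when the Fermi energy lies in the continuous spectrum is Anderson's orthogonality catastrophe, see \cite{GKMO,FP}. At such energies the difference of the projections need not be compact, even for rank one \cite{KM}. Theorem~\ref{thm:fermi} gives, for rank one, a necessary and sufficient condition for the overlap to be non-zero. We know of no earlier extension of \eqref{eq:gebert} to higher rank or to energies in the spectrum.

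Gebert applied \eqref{eq:gebert} to the rank-one case of the subspace perturbation problem of Kostrykin, Makarov and Motovilov \cite{KMM}. In Section~\ref{sec:subspace} we settle that problem for all bounded perturbations and give the optimal bound.

\section{Model and results}

Throughout, $A$ is a self-adjoint operator on a separable Hilbert space $\cH$. We write $\cS^1$ and $\cS^2$ for the trace class and the Hilbert--Schmidt class, and $\|\cdot\|_2$ for the norm of $\cS^2$. Except in Sections~\ref{sec:subspace} and~\ref{sec:pfsubspace},
$$
B:=A+V,\qquad 0\le V\in\cS^1 .
$$
By Krein's theorem, see \cite[Ch.~8]{Y}, there is a unique real $\xi\in L^1(\R)$, the spectral shift function, with
\begin{equation}\label{eq:krein}
\det\big(\id+V(A-z)^{-1}\big)=\exp\int_\R\frac{\xi(x)}{x-z}\dd x,\qquad z\in\CC\setminus\R .
\end{equation}
It satisfies $0\le\xi\le\rank V$ and $\int\xi=\tr V$, and it is additive under successive perturbations. Hence, if $0\le V_1\le V_2\le V$, the spectral shift function of the pair $A+V_1$, $A+V_2$ is at most $\xi$. We also use the Birman--Solomyak formula \cite{BS}: for bounded Borel functions $f$,
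\begin{equation}\label{eq:BS}
\int_\R f(x)\xi(x)\dd x=\int_0^1\tr\big(Vf(A+tV)\big)\dd t .
\end{equation}

Fix $-\infty\le E_1<E_2<\dots<E_{2N}\le\infty$ and put
$$
I:=\R\cap\bigcup_{i=1}^N[E_{2i-1},E_{2i}],\qquad P:=\id_I(A),\qquad Q:=\id_I(B).
$$
With $Q^\perp:=\id-Q$ we define
\begin{equation}\label{eq:Phi}
\Phi(A,B):=-\ln\det(\id-PQ^\perp P)=\sum_{m\ge1}\frac1m\tr\big((PQ^\perp P)^m\big)\in[0,\infty].
\end{equation}
The series serves as the definition if $PQ^\perp P\notin\cS^1$. For functions $f,g\ge0$ let
$$
J(f,g):=\int_I\dd x\int_{I^c}\dd y\,\frac{f(x)g(y)}{(y-x)^2}.
$$
We cut $\xi$ into the layers $\xi^{(n)}:=\min\{1,(\xi-n+1)_+\}$, so that $\xi=\sum_{n\ge1}\xi^{(n)}$, and set
$$
J_+(\xi):=\sum_{n\ge1}J(\xi^{(n)},\xi^{(n)}),\qquad J_-^r(\xi):=\sum_{n=1}^rJ(\xi^{(n)},\xi^{(r+1-n)}).
$$
For integer-valued $\xi\le r$ these are the two integrals in \eqref{eq:intro}. One always has $J_+(\xi)\le J(\xi,\xi)$.

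\begin{theorem}\label{thm:main}
Assume that no point of $\partial I$ is an eigenvalue of $A$ or $B$, and that $J_+(\xi)<\infty$. Then $PQ^\perp P\in\cS^1$ and
\begin{equation}\label{eq:upper}
\Phi(A,B)\le J_+(\xi).
\end{equation}
If in addition $\rank V\le r<\infty$, then
\begin{equation}\label{eq:lower}
\Phi(A,B)\ge J^r_-(\xi).
\end{equation}
In particular, $\Phi(A,B)=J(\xi,\xi)$ if $V$ has rank one.
\end{theorem}

\begin{remarks}
(i) Under the assumptions of \cite[Thm.~2.1]{G}, $\xi$ vanishes near $\partial I$, so $J_+(\xi)<\infty$. Much less is needed. It suffices that at each $E\in\partial I$ either $\xi$ vanishes on one side of $E$, or $\xi(x)=O(|\ln|x-E||^{-\beta})$ with $\beta>1/2$. Thus $E$ may be a band edge or an interior point of the absolutely continuous spectrum.

(ii) The measure $(y-x)^{-2}\dd x\dd y$ is M\"obius invariant. The theorem therefore extends to operators $c<A\le B$, with $c\in\varrho(A)$, whose resolvents differ by a trace-class operator. One applies it to $(c-A)^{-1}\le(c-B)^{-1}$ and defines $\xi$ by the invariance principle.
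\end{remarks}

\begin{corollary}\label{cor:diff}
Under the assumptions of Theorem~\ref{thm:main} we have $P-Q\in\cS^2$ and
$$
-\ln\det\big(\id-(P-Q)^2\big)\le2J_+(\xi),\qquad \|P-Q\|^2\le1-e^{-J_+(\xi)}<1 .
$$
If $\rank V\le r$, then also $-\ln\det(\id-(P-Q)^2)\ge2J^r_-(\xi)$.
\end{corollary}

\begin{proof}
The operator $(P-Q)^2$ is the orthogonal sum of $PQ^\perp P$ and $P^\perp QP^\perp$. Apply the theorem to $I$ and to the closure of $I^c$; both sets give the same $J_+$ and $J_-^r$. For the norm bound use $\det(\id-X)\le1-\|X\|$ for $0\le X\le\id$.
\end{proof}

The next theorem shows that no better bounds in terms of $\xi$ and the rank exist.

\begin{theorem}\label{thm:sharp}
Let $0\le\xi\in L^1(\R)$ satisfy $J_+(\xi)<\infty$ and $\int_{E-\delta}^{E+\delta}\xi=o(\delta)$ as $\delta\downarrow0$ for each $E\in\partial I$. Consider all pairs as in Theorem~\ref{thm:main} with spectral shift function $\xi$. The set of values of $\Phi$ on these pairs is $[0,J_+(\xi)]$. If $\xi\le r$, the set of values on the pairs with $\rank V\le r$ is $[J^r_-(\xi),J_+(\xi)]$.
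\end{theorem}

For Fermi projections and rank one, the finiteness assumption can be dropped as well.

\begin{theorem}\label{thm:fermi}
Let $V$ have rank one and let $I=(-\infty,E]$, where $E$ is not an eigenvalue of $A$ or $B$. Then $\Phi(A,B)=J(\xi,\xi)$ as an identity in $[0,\infty]$.
\end{theorem}

\begin{remarks}
(i) For general $I$, the finiteness assumption is needed in \eqref{eq:lower}. If $V$ has rank one and $\xi=1$ near $\partial I$, then $J(\xi,\xi)=\infty$ while $\Phi$ can be finite \cite[Thm.~2.7]{G}.

(ii) The case $V\le0$ follows by exchanging $A$ and $B$. Without a sign condition, no upper bound in terms of $\xi$ is possible. Indeed, two unitarily equivalent Hermitian $2\times2$ matrices have $\xi=0$, and $\Phi$ can take any value in $[0,\infty]$.

(iii) Gebert \cite[Rem.~2.8]{G} conjectured a formula like \eqref{eq:gebert} for trace-class perturbations, with an unspecified numerator. We do not construct an explicit numerator. Theorem~\ref{thm:sharp} shows that it cannot be determined by $\xi$ and the rank alone.
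\end{remarks}

\subsection{The subspace perturbation problem}\label{sec:subspace}

Let $\Sigma\subset\sigma(A)$ satisfy
\begin{equation}\label{eq:sep}
\delta:=\dist(\Sigma,\sigma(A)\setminus\Sigma)\in(0,\infty),
\end{equation}
and let $\widetilde\Sigma$ be the open $\delta/2$-neighbourhood of $\Sigma$. A self-adjoint perturbation with $\|V\|<\delta/2$ keeps the two parts of the spectrum apart. The question raised in \cite{KMM} is whether this condition alone forces $\|\id_\Sigma(A)-\id_{\widetilde\Sigma}(A+V)\|<1$.

For arbitrary $\Sigma$, the conclusion was proved under the stronger condition $\|V\|<c\,\delta$ in \cite{KMM,MS,AM,Se18}. The best constant we know of is Seelmann's $c=0.4548\ldots$ \cite{Se18}. For $V\ge0$ the natural condition is $\|V\|<\delta$. It was known to suffice for rank one, with the bound $\|V\|/\delta$ \cite[Thm.~2.10]{G}, while general $V\ge0$ required $\|V\|<0.9096\ldots\cdot\delta$ \cite{Se19}.

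For bounded $A$ and non-negative $V\in\cS^1$, Corollary~\ref{cor:diff} already gives a positive answer. A separate argument gives the complete result.

\begin{theorem}\label{thm:subspace}
Assume \eqref{eq:sep}, and let $V$ be any bounded self-adjoint operator with $\|V\|<\delta/2$. Then
\begin{equation}\label{eq:subspace}
\|\id_\Sigma(A)-\id_{\widetilde\Sigma}(A+V)\|\le\sin\Big(\frac\pi2\,\frac{\|V\|}{\delta}\Big)<\frac1{\sqrt2}.
\end{equation}
For every value of $\|V\|/\delta$ in $[0,1/2)$ there is an example with equality in the first inequality.
\end{theorem}

If $V\ge0$ and $\|V\|<\delta$, we apply the theorem to $A+\|V\|/2$ and $V-\|V\|/2$ and obtain
$$
\|\id_\Sigma(A)-\id_{\Sigma+[0,\|V\|]}(A+V)\|\le\sin\Big(\frac\pi4\,\frac{\|V\|}{\delta}\Big).
$$
This improves \cite[Thm.~2.10]{G} even for rank one.

\section{Proofs}

If $\rank V\le r<\infty$, we write $V=K^*K$ with $K:\cH\to\CC^r$. The resolvent identity gives
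\begin{equation}\label{eq:F}
F(z):=\id+K(A-z)^{-1}K^*,\qquad F(z)^{-1}=\id-K(B-z)^{-1}K^*,
\end{equation}
and $\det F(z)$ is the function in \eqref{eq:krein}.

\subsection{Proof of Theorem~\ref{thm:main} for matrices}\label{sec:matrices}

In this section $\dim\cH<\infty$. Then $\xi(x)$ is the number of eigenvalues of $A$ below $x$ minus that of $B$. For real $x\in\varrho(A)$, the matrix $\big(\begin{smallmatrix}A-x&K^*\\K&-\id\end{smallmatrix}\big)$ is congruent to both $(A-x)\oplus(-F(x))$ and $(B-x)\oplus(-\id)$. Hence $x\in\varrho(B)$ if and only if $F(x)$ is invertible, and in that case
\begin{equation}\label{eq:inertia}
\xi(x)=\text{number of negative eigenvalues of }F(x).
\end{equation}
We call $s\in\R$ a \emph{gap point} if $s\in\varrho(A)\cap\varrho(B)$ and $\xi(s)=0$. Equivalently, $s\in\varrho(A)$ and $F(s)>0$. At a gap point,
\begin{equation}\label{eq:mono}
(s-B)^{-1}-(s-A)^{-1}=(A-s)^{-1}K^*F(s)^{-1}K(A-s)^{-1}\ge0 .
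\end{equation}

A pair of matrices $A\le B$ is \emph{admissible} if all points of $\partial I$ are gap points. Then $P$ and $Q$ have equal rank. For orthonormal bases $(\varphi_j)$ of $\ran P$ and $(\psi_k)$ of $\ran Q$ we have
\begin{equation}\label{eq:overlap}
e^{-\Phi(A,B)}=\big|\det(\la\varphi_j,\psi_k\ra)_{j,k}\big|^2,
\end{equation}
and $\Phi$ is unchanged when $I$ and $I^c$ are exchanged, see \cite[Lemma~3.3]{G}.

\begin{proposition}\label{prop:upper}
Every admissible pair satisfies $\Phi(A,B)\le J_+(\xi)$.
\end{proposition}

\begin{proposition}\label{prop:lower}
Every admissible pair with $\rank V\le r$ satisfies $\Phi(A,B)\ge J^r_-(\xi)$.
\end{proposition}

We begin with three lemmas. For a finite union $T$ of disjoint intervals $[\alpha_l,\beta_l]$ with $\alpha_l<\beta_l$, put
\begin{equation}\label{eq:fT}
f_T(z):=\exp\int_T\frac{\dd y}{y-z}=\prod_l\frac{\beta_l-z}{\alpha_l-z}=1+\sum_l\frac{c_l}{\alpha_l-z}.
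\end{equation}
Here $c_l>0$. The function $f_T$ is negative in the interior of $T$ and positive on $\R\setminus T$.

\begin{lemma}\label{lem:finite}
For an admissible pair, $Q:\ran P\to\ran Q$ is bijective. Hence $\Phi(A,B)<\infty$.
\end{lemma}

\begin{proof}
The spectra are bounded, so we may assume that $I$ is bounded. By \eqref{eq:mono} and \eqref{eq:fT}, $f_I(A)\le f_I(B)$. A non-zero $u\in\ran Q\cap\ker P$ would give
$$
0<\la u,f_I(A)u\ra\le\la u,f_I(B)u\ra<0 .
$$
Thus $P:\ran Q\to\ran P$ is injective. Since the ranks agree, this map and its adjoint are bijective.
\end{proof}

By the lemma, $\cH$ is the direct sum of $\ran Q^\perp$ and $\ran P$. Let $\Pi$ be the projection onto $\ran Q^\perp$ along $\ran P$, and let $\Gamma:=\id-\Pi$. Then $\Gamma=(Q|_{\ran P})^{-1}Q$. The range of $\Pi$ is invariant under $B$ and its kernel is invariant under $A$. Therefore
\begin{equation}\label{eq:riccati}
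\Pi V\Pi=B\Pi-\Pi A,\qquad \Gamma V\Gamma=\Gamma B-A\Gamma .
\end{equation}
The matrix $M$ in the next lemma will arise as a Lagrange multiplier.

\begin{lemma}\label{lem:key}
Let $(A,B)$ be admissible, and let $M\ge0$ satisfy $MV=0$ and $[B,M]=\Pi-\Pi^*$. Let $b\in I\setminus\sigma(A)$ be an eigenvalue of $B$ that is a limit of gap points, and put $Q_b:=\id_{\{b\}}(B)$. Then
$$
\tr(MQ_b)\le\int_{I^c}\frac{\xi(y)}{(y-b)^2}\dd y .
$$
\end{lemma}

\begin{proof}
For a gap point $s$, put
$$
\hat A:=(s-A)^{-1},\quad \hat B:=(s-B)^{-1},\quad \hat V:=\hat B-\hat A=\hat BV\hat A,\quad \hat M:=(B-s)M(B-s).
$$
Then $\hat V\ge0$ by \eqref{eq:mono}, $\hat M\hat V=0$ and $[\hat B,\hat M]=[B,M]=\Pi-\Pi^*$. As in \eqref{eq:riccati},
\begin{equation}\label{eq:Y}
Y(s):=\Pi\hat V\Pi=\hat B\Pi-\Pi\hat A=(s-B)^{-1}Q^\perp\Pi-\Pi P^\perp(s-A)^{-1}.
\end{equation}
In particular, $[\hat B,\Pi]=\Pi\hat V\Pi-\Pi\hat V$.

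Let $R:=\hat V^{1/2}$ and $X:=R\Pi R$. Since $\hat MR=0=R\hat M$, we have $X-X^*=R[\hat B,\hat M]R=0$. Moreover,
$$
-2RMR=R[\hat B,[\hat B,\hat M]]R=R[\hat B,\Pi-\Pi^*]R=2X^2-X\hat V-\hat VX .
$$
The left-hand side is non-positive. If $Xu=\lambda u$ with $\|u\|=1$, it follows that $\lambda^2\le\lambda\la u,\hat Vu\ra$, so $\lambda\ge0$. The matrices $Y(s)=(\Pi R)(R\Pi)$ and $X=(R\Pi)(\Pi R)$ have the same eigenvalues. Hence $\sigma(Y(s))\subset[0,\infty)$.

The last expression in \eqref{eq:Y} extends continuously to $s=b$. Thus $\sigma(Y(b))\subset[0,\infty)$. Since $\Pi Q^\perp=Q^\perp$ and $P^\perp\Pi=P^\perp$, and $\xi$ vanishes on $\partial I$,
\begin{equation}\label{eq:trY}
\tr Y(b)=\tr\big((b-B)^{-1}Q^\perp\big)-\tr\big((b-A)^{-1}P^\perp\big)=\int_{I^c}\frac{\xi(y)}{(y-b)^2}\dd y .
\end{equation}

Now let $u\in\ran Q_b$. Then $\Pi^*u=0$, so $(B-b)Mu=[B,M]u=\Pi u$. Applying $Q$ shows that $QMu=Q_bMu$. Since $VM=0$, we also have $(A-b)Mu=\Pi u$. Consequently
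$$
Y(b)\Pi u=-Q^\perp Mu+\Pi Mu=\Pi QMu=\Pi Du,\qquad D:=Q_bM|_{\ran Q_b}\ge0 .
$$
If $\Pi u=0$, then $Mu=0$ because $b\notin\sigma(A)$. Hence $\Pi$ is injective on $\ran D$. The non-zero eigenvalues of $D$, with their multiplicities, are therefore eigenvalues of $Y(b)$. The other eigenvalues of $Y(b)$ are non-negative, so $\tr D\le\tr Y(b)$. Now use \eqref{eq:trY}.
\end{proof}

\begin{lemma}\label{lem:block}
Let $a_1\le b_1<a_2\le b_2<\dots<a_L\le b_L$, where no $[a_i,b_i]$ meets $\partial I$. Suppose that $A\le B$ have spectra $\{a_i\}$ and $\{b_i\}$, and that $a_i$ and $b_i$ have the same multiplicity $m_i$. Then $\Phi(A,B)\le J_+(\xi)$.
\end{lemma}

\begin{proof}
We use induction on $L$. For $L=1$ we have $\Phi=0$. Suppose that the claim holds for $L-1$ and fails for a pair with $L$ intervals.

Consider the compact set of all $C\ge A$ that have, for each $i$, an eigenvalue of multiplicity $m_i$ in $[a_i,b_i]$. Every such pair $(A,C)$ is admissible. Let $\xi_C$ be its spectral shift function. By Lemma~\ref{lem:finite},
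$$
\Psi(C):=\Phi(A,C)-J_+(\xi_C)-\eps\tr(C-A)
$$
is finite and continuous on this set. Fix $\eps>0$ so small that its maximum is positive. From now on $B$ denotes a maximiser, and $b_i$, $V$, $\xi$, $\Pi$ refer to this $B$.

Suppose that $b_i=a_i$ for some $i$. By monotonicity, the corresponding eigenvalues of $A+tV$ are constant for $t\in[0,1]$. First-order perturbation theory shows that the compression of $V$ to $\ker(A-a_i)$ is zero. Since $V\ge0$, it vanishes on this subspace. Splitting the subspace off and using the induction hypothesis gives $\Psi(B)\le0$, a contradiction. Hence $a_i<b_i$ for all $i$, and $\sigma(A)\cap\sigma(B)=\emptyset$.

Choose $i$ with $m_i$ maximal and put $b:=b_i$. Exchanging $I$ and $I^c$ if necessary, we assume $b\in I$. For skew-adjoint $Z$, let
$$
B(t):=e^{tZ}(B-tQ_b)e^{-tZ}.
$$
Let $\Lambda(Z)$ and $S_0$ be the compressions of $[Z,B]$ and $Q_b$ to $\ker V$. If $\Lambda(Z)-S_0$ is positive definite, taking a Schur complement shows that $B(t)\ge A$ for small $t>0$. Then $B(t)$ competes in the maximisation.

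By \eqref{eq:overlap}, $e^{-\Phi(A,B(t))}$ is the squared modulus of the determinant of $Qe^{-tZ}:\ran P\to\ran Q$. Thus
$$
\frac{\mathrm d}{\mathrm dt}\Phi(A,B(t))\Big|_{t=0}=2\re\tr(\Gamma Z)=-\ell(Z),\qquad \ell(Z):=\tr\big((\Pi-\Pi^*)Z\big).
$$
By the choice of $i$, $\min\{m_i,\xi(y)\}=\xi(y)$. The derivative of $J_+(\xi_{B(t)})$ at $t=0$ is therefore $-\int_{I^c}\xi(y)(y-b)^{-2}\dd y$. Maximality of $B$ gives
\begin{equation}\label{eq:var}
\ell(Z)\ge\gamma:=\int_{I^c}\frac{\xi(y)}{(y-b)^2}\dd y+\eps m_i\qquad\text{whenever }\Lambda(Z)>S_0 .
\end{equation}
If $\ker V=\{0\}$, the condition on $Z$ is void and $Z=0$ gives a contradiction. So let $\ker V\ne\{0\}$.

We identify Hermitian operators on $\ker V$ with Hermitian matrices $M$ satisfying $MV=0$. For these, $\tr(M\Lambda(Z))=\tr([B,M]Z)$. If this vanishes for all $Z$, then $\ran M$ is a $B$-invariant subspace of $\ker V$. Since $A$ and $B$ have no common eigenvalue, $M=0$. Hence the real-linear map $\Lambda$ is onto the Hermitian operators on $\ker V$.

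In particular, the condition in \eqref{eq:var} can be met. As $\ell$ is bounded below under this condition, it vanishes on $\ker\Lambda$. Thus $\ell(Z)=\tr(M\Lambda(Z))$ for some Hermitian $M$ with $MV=0$, which means $[B,M]=\Pi-\Pi^*$. Now \eqref{eq:var} says that $\tr(MS)\ge\gamma$ for all $S>S_0$ on $\ker V$. This forces $M\ge0$ and $\tr(MQ_b)\ge\gamma$. The points slightly to the right of $b$ are gap points, so this contradicts Lemma~\ref{lem:key}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
We reduce to Lemma~\ref{lem:block} by creating additional gap points. Choose $s_0<\dots<s_L$ in $\varrho(A)\cap\varrho(B)$, including all points of $\partial I$, such that $(s_0,s_L)$ contains both spectra. Take the mesh so fine that the cells $[s_i,s_{i+1})$ adjacent to $\partial I$ contain no spectrum.

Let $C_i$ be the spectral projection of $F(s_i)$ for its negative eigenvalues. It has rank $\xi(s_i)$ by \eqref{eq:inertia}. On $\cH\oplus\bigoplus_i\ran C_i$ define
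$$
A':=A\oplus\bigoplus_is_i,\qquad K_\eps\big(u,(u_i)_i\big):=Ku+\eps\sum_iu_i,\qquad B_\eps:=A'+K_\eps^*K_\eps .
$$
The function \eqref{eq:F} of this pair is $F(z)+\eps^2\sum_iC_i/(s_i-z)$. For small $\eps>0$ it is positive definite immediately to the left of each $s_i$. Indeed, its regular part there is positive definite on $\ker C_i$, and the coefficient of $C_i$ tends to $+\infty$. Hence $A'$ and $B_\eps$ have the same number
$$
m_i=\xi(s_i)+\tr\id_{(s_i,s_{i+1})}(A)
$$
of eigenvalues in $[s_i,s_{i+1})$. This number is zero for the cells adjacent to $\partial I$.

In each cell, lower all eigenvalues of $A'$ to the smallest one and raise all eigenvalues of $B_\eps$ to the largest one. This preserves the operator inequality and the spectral projections for $I$. Lemma~\ref{lem:block} applies to the resulting pair and gives
$$
\Phi(A',B_\eps)\le J_+(\zeta),\qquad\zeta:=\sum_im_i1_{[s_i,s_{i+1})}.
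$$
As $\eps\to0$, the left-hand side tends to $\Phi(A,B)$. Now let the mesh tend to zero with $s_0$ and $s_L$ fixed. Then $\zeta\to\xi$ boundedly and almost everywhere, and $\zeta$ vanishes on a fixed neighbourhood of $\partial I$. Thus $J_+(\zeta)\to J_+(\xi)$.
\end{proof}

For the lower bound we construct a dual pair. The construction uses the factorisation of a rational matrix function by a supporting projection, which is standard, see \cite{BGK}.

\begin{proof}[Proof of Proposition~\ref{prop:lower}]
Admissibility is an open condition on $(A,K)$, and both sides of the claim are continuous. We may therefore assume that $A$ and $B$ have simple and disjoint spectra, since this holds outside a proper algebraic subset.

Let $T\subset I^c$ be a finite union of disjoint intervals $[\alpha_l,\beta_l]$ whose endpoints are gap points and which contains all eigenvalues of $A$ and $B$ in $I^c$. Then $\xi=0$ on $I^c\setminus T$. We construct an admissible pair $(A^\flat,B^\flat)$ such that
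\begin{equation}\label{eq:dual}
\xi^\flat=\xi1_I+(r-\xi)1_T,\qquad \Phi(A,B)+\Phi(A^\flat,B^\flat)=J(\xi,1_T).
\end{equation}
The claim then follows from Proposition~\ref{prop:upper} for $(A^\flat,B^\flat)$, because
$$
\xi(x)-\min\{\xi(x),r-\xi(y)\}=(\xi(x)+\xi(y)-r)_+ .
$$

Put $G(z):=\id-K(B-z)^{-1}\Pi K^*$. By \eqref{eq:riccati} and the resolvent identity,
$$
G(z)^{-1}=\id+K\Pi(A-z)^{-1}K^*,\qquad H(z):=F(z)G(z)=\id+K(A-z)^{-1}\Gamma K^* .
$$
Thus $G$ and $G^{-1}$ have poles only in $T$, and $H$ has poles only in $I$. Again by \eqref{eq:riccati},
$$
\det G(z)=\det\big((B-z)^{-1}\Pi(A-z)|_{\ran\Pi}\big)=\frac{\det\big((A-z)|_{\ran P^\perp}\big)}{\det\big((B-z)|_{\ran Q^\perp}\big)}=\exp\Big(-\int_T\frac{\xi(y)}{y-z}\dd y\Big).
$$
With $f:=f_T$ from \eqref{eq:fT}, define
$$
F^\flat(z):=f(z)\,G(\bar z)^*F(z)G(z)=f(z)\,H(\bar z)^*F(z)^{-1}H(z).
$$
By the first expression, the poles of $F^\flat$ outside $T$ are the eigenvalues of $A$ in $I$, and there $f>0$. By the second, a pole in $T$ is either an eigenvalue of $B$, where $f<0$, or a point $\alpha_l$, where $F^{-1}>0$. In view of the signs in \eqref{eq:F} and \eqref{eq:fT}, we obtain a finite sum
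$$
F^\flat(z)=\id+\sum_p\frac{R_p}{p-z}\qquad\text{with }R_p\ge0 .
$$
On $\bigoplus_p\ran R_p$ put $A^\flat:=\bigoplus_pp$, $K^\flat(u_p)_p:=\sum_pR_p^{1/2}u_p$ and $B^\flat:=A^\flat+(K^\flat)^*K^\flat$. Then $F^\flat$ is the function \eqref{eq:F} of this pair. The pair is admissible since $F^\flat>0$ on $\partial I$. The formula for $\xi^\flat$ follows from $\det F^\flat=f^r(\det G)^2\det F$ and \eqref{eq:krein}.

Let $a_j$ and $b_k$ be the eigenvalues of $A$ and $B$ in $I$, with normalised eigenvectors $\varphi_j$ and $\psi_k$. The eigenvalues of $A^\flat$ in $I$ are the $a_j$, and they are simple. Since $\xi^\flat=\xi$ on $I$, those of $B^\flat$ are the $b_k$, and they are simple too. Compare the residues of $F^\flat$ at $a_j$ and of $(F^\flat)^{-1}$ at $b_k$. For suitable phases of the normalised eigenvectors, this gives
\begin{align*}
K^\flat\varphi_j^\flat&=f(a_j)^{1/2}G(a_j)^*K\varphi_j=f(a_j)^{1/2}K\Gamma^*\varphi_j,\\
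K^\flat\psi_k^\flat&=f(b_k)^{-1/2}G(b_k)^{-1}K\psi_k=f(b_k)^{-1/2}K\Gamma\psi_k .
\end{align*}
Here we used $V\varphi_j=(B-a_j)\varphi_j$ and $V\psi_k=(b_k-A)\psi_k$. The scalar product of the left-hand sides is $(b_k-a_j)\la\varphi^\flat_j,\psi^\flat_k\ra$. With the second identity in \eqref{eq:riccati} we find
$$
\la\varphi^\flat_j,\psi^\flat_k\ra=f(a_j)^{1/2}f(b_k)^{-1/2}\la\varphi_j,\Gamma\psi_k\ra .
$$
The map $\Gamma:\ran Q\to\ran P$ is the inverse of $Q:\ran P\to\ran Q$. Hence \eqref{eq:overlap} yields
$$
\Phi(A,B)+\Phi(A^\flat,B^\flat)=\sum_k\ln f(b_k)-\sum_j\ln f(a_j)=\int_I\xi(x)(\ln f)'(x)\dd x=J(\xi,1_T).
$$
This proves \eqref{eq:dual}.
\end{proof}

\subsection{General operators: Approximation without a spectral gap}\label{sec:approx}

As in \cite{G}, we pass from matrices to operators by approximation. Since there is no gap at $\partial I$, we have to open one at a small cost.

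We write $(A_k,V_k)\to(A,V)$ if $A_k\to A$ in the norm resolvent sense and $0\le V_k\to V$ in $\cS^1$. Quantities belonging to $A_k$ and $B_k:=A_k+V_k$ carry the index $k$. For bounded continuous $f$ we then have $f(A_k+tV_k)\to f(A+tV)$ strongly \cite[Thm.~VIII.20]{RS}. By \eqref{eq:BS}, $\xi_k\dd x\to\xi\dd x$ weakly as finite measures.

Call $t\in[0,1]$ \emph{regular} if $A+tV$ has no eigenvalue in $\partial I$. For regular $t$,
$$
P_k(t):=\id_I(A_k+tV_k)\to P(t):=\id_I(A+tV)\quad\text{strongly},
$$
see \cite[Thm.~VIII.24]{RS}. If $0$ and $1$ are regular, Fatou's lemma in \eqref{eq:Phi} gives
\begin{equation}\label{eq:lsc}
\Phi(A,B)\le\liminf_k\Phi(A_k,B_k).
\end{equation}
If $0$ is regular, then so is almost every $t$. Indeed, an eigenvector of $A+tV$ for $E\in\partial I$ cannot lie in $\ker V$, so $\tr(V\id_{\{E\}}(A+tV))>0$. By \eqref{eq:BS} this happens only for a null set of $t$.

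For the rest of this section we assume $\rank V\le r<\infty$ and $J(\xi,\xi)<\infty$. For $\zeta\ge0$, let $J^\eta(\zeta)$ be the part of the integral $J(\zeta,\zeta)$ over $|x-y|\le\eta$, and put
$$
\cP_{E,\delta}(\zeta):=\int_\R\frac{\delta\,\zeta(x)}{(x-E)^2+\delta^2}\dd x .
$$
For a unit vector $u\in\CC^r$, the function $\la u,F(z)u\ra$ is the determinant \eqref{eq:krein} for the perturbation $|K^*u\ra\la K^*u|\le V$, which has rank at most one. Hence it has no zeros off $\R$, and
\begin{equation}\label{eq:arg}
0\le\arg\la u,F(E+i\delta)u\ra\le\cP_{E,\delta}(\min\{1,\xi\}).
\end{equation}

\begin{lemma}\label{lem:scale}
Let $0<\eps<1/2$, and let $\xi'$ be the spectral shift function of the pair $A+\eps V$, $B-\eps V$. Then $\liminf_{\delta\downarrow0}\cP_{E,\delta}(\xi')=0$ for every $E\in\partial I$.
\end{lemma}

\begin{proof}
We may take $E=0$. Put $q_\pm(\delta):=\int_0^\infty\delta\,\xi(\pm x)(x^2+\delta^2)^{-1}\dd x$. The function $\xi(-x)\xi(y)(x+y)^{-2}$ is integrable over $(0,\infty)^2$, and $(x^2+\delta^2)(y^2+\delta^2)\ge\delta^2(x+y)^2$. By dominated convergence, $q_+q_-\to0$ as $\delta\downarrow0$.

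Each half-line contributes at most $\min\{\pi/2,q_\pm\}$ to the right-hand side of \eqref{eq:arg}. For small $\delta$, the eigenvalues $w_1,\dots,w_r$ of $F(i\delta)$ therefore satisfy $0\le\arg w_j\le3\pi/4$. By \eqref{eq:krein} and additivity,
$$
h(\delta):=\int_\R\frac{x\,\xi'(x)}{x^2+\delta^2}\dd x=\sum_{j=1}^r\ln\Big|\frac{\eps+(1-\eps)w_j}{1-\eps+\eps w_j}\Big| .
$$
The summands are bounded on this sector, so $h$ stays bounded as $\delta\downarrow0$. Hence $\delta\,\mathrm dh/\mathrm d\delta\to0$ along some sequence $\delta_m\downarrow0$. Now
$$
-\delta\frac{\mathrm dh}{\mathrm d\delta}=p_+-p_-,\qquad p_\pm(\delta):=\int_0^\infty\frac{2t\,\xi'(\pm\delta t)}{(1+t^2)^2}\dd t\le q_\pm(\delta).
$$
Along the sequence, both $p_+-p_-$ and $p_+p_-$ tend to zero, and so do $p_\pm$. Thus $\xi'(\delta_m\,\cdot)\to0$ locally in measure. Since $0\le\xi'\le r$, we get $\cP_{0,\delta_m}(\xi')=\int\xi'(\delta_mt)(1+t^2)^{-1}\dd t\to0$.
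\end{proof}

If $A$ has finite spectrum, the smallest $A$-invariant subspace containing $\ran V$ is finite dimensional. On its orthogonal complement $A=B$, so that part contributes neither to $\Phi$ nor to $\xi$. The results of Section~\ref{sec:matrices} therefore apply to such pairs.

\begin{proposition}\label{prop:approx}
There are $(A_k,V_k)\to(A,V)$ with $V_k\le V$ such that $A_k$ has finite spectrum, $(A_k,B_k)$ is admissible, and
\begin{equation}\label{eq:UI}
\lim_{\eta\downarrow0}\limsup_{k\to\infty}J^\eta(\xi_k)=0 .
\end{equation}
\end{proposition}

\begin{proof}
Fix an integer $k_0\ge4$ such that distinct points of $\partial I$ are more than $2/k_0$ apart, and let $k\ge k_0$. Put $A':=A+V/k$ and $V_k:=(1-2/k)V=K_k^*K_k$. The spectral shift function $\xi'$ of $A'$, $A'+V_k$ satisfies $\xi'\le\xi$. By Lemma~\ref{lem:scale} there are $\delta_E\in(0,1/k)$ with $\cP_{E,\delta_E}(\xi')<1/k$ for $E\in\partial I$. Let $W$ be the union of the disjoint windows $W_E:=[E-\delta_E,E+\delta_E)$.

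Suitable step functions of $A'$ have finite spectrum and approximate $A'$ in the norm resolvent sense. By weak convergence of the spectral shift functions, we can choose such an operator $A''$ with $\|(A''-i)^{-1}-(A'-i)^{-1}\|\le1/k$ for which the spectral shift function $\xi''$ of $A''$, $A''+V_k$ satisfies
\begin{equation}\label{eq:choice}
\cP_{E,\delta_E}(\xi'')<\frac1k\quad(E\in\partial I),\qquad J^{1/j}(\xi''1_{W^c})\le J^{1/j}(\xi)+\frac1k\quad(k_0\le j\le k).
\end{equation}
For the second condition, note that the kernel is bounded on $(I\setminus W)\times(I^c\setminus W)$.

Let $\kappa(t):=E-\delta_E$ for $t\in W_E$ and $\kappa(t):=t$ for $t\notin W$. Put $A_k:=\kappa(A'')$. Then $(A_k,V_k)\to(A,V)$. Let $F''$ and $F_k$ be the functions \eqref{eq:F} of $(A'',K_k)$ and $(A_k,K_k)$. For $x\notin W$ and $t\neq x$ we have $(\kappa(t)-x)^{-1}\ge(t-x)^{-1}$. Thus $F_k(x)\ge F''(x)$ away from the poles, and \eqref{eq:inertia} gives
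\begin{equation}\label{eq:outside}
\xi_k\le\xi''\quad\text{almost everywhere on }W^c .
\end{equation}

Let $E\in\partial I$ and $\delta:=\delta_E$. For all real $t$,
$$
\frac1{\kappa(t)-E}\ge\frac{t-E-3\delta}{(t-E)^2+\delta^2}.
$$
For $t\in W_E$ this reads $(t-E)^2+\delta(t-E)\le2\delta^2$. For $t\notin W_E$ it holds because the left-hand side is at least $1/(t-E)$ and $|t-E|\ge\delta$. It follows that
$$
F_k(E)\ge\re F''(E+i\delta)-3\im F''(E+i\delta)>0 .
$$
The last step uses \eqref{eq:arg} for $F''$, \eqref{eq:choice} and $\tan(1/4)<1/3$. So $(A_k,B_k)$ is admissible. As $F_k$ is increasing on $[E,E+\delta)$, we also have $\xi_k=0$ there.

Finally, let $k_0\le j\le k$. Two points contributing to $J^{1/j}(\xi_k)$ lie on opposite sides of some $E\in\partial I$. Neither lies in a window other than $W_E$, and the right one does not lie in $W_E$. By \eqref{eq:outside}, the pairs whose left point lies in $W_E$ contribute at most
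$$
r\delta_E\int_{E+\delta_E}^\infty\frac{\xi''(y)}{(y-E)^2}\dd y\le2r\,\cP_{E,\delta_E}(\xi'')\le\frac{2r}k .
$$
The remaining pairs are controlled by \eqref{eq:outside} and \eqref{eq:choice}. Altogether,
$$
J^{1/j}(\xi_k)\le J^{1/j}(\xi)+(1+4Nr)/k .
$$
Since $J(\xi,\xi)<\infty$, this implies \eqref{eq:UI}.
\end{proof}

\begin{proposition}\label{prop:convJ}
For this sequence, $\limsup_kJ_+(\xi_k)\le J_+(\xi)$ and $\liminf_kJ^r_-(\xi_k)\ge J^r_-(\xi)$.
\end{proposition}

\begin{proof}
The measures $\xi_k\dd x$ are tight. Every subsequence therefore has a further subsequence along which $\xi_k^{(n)}\dd x\to\theta_n\dd x$ weakly for $1\le n\le r$. Here $0\le\theta_n\le1$ and $\sum_n\theta_n=\xi$. On $|x-y|>\eta$ the kernel of $J$ is bounded and almost everywhere continuous. Together with \eqref{eq:UI}, this gives $J(\xi_k^{(n)},\xi_k^{(m)})\to J(\theta_n,\theta_m)$.

It remains to check that, for every permutation $\tau$ of $\{1,\dots,r\}$,
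$$
\sum_n\xi^{(n)}(x)\xi^{(r+1-n)}(y)\le\sum_n\theta_n(x)\theta_{\tau(n)}(y)\le\sum_n\xi^{(n)}(x)\xi^{(n)}(y).
$$
The middle expression is bilinear. The extreme points of the polytope $\{\theta\in[0,1]^r:\sum_n\theta_n=\xi(x)\}$ are the permutations of $(\xi^{(n)}(x))_n$. So both bounds follow from the rearrangement inequality.
\end{proof}

\begin{proposition}\label{prop:convPhi}
If $0$ and $1$ are regular, the same sequence satisfies $\Phi(A_k,B_k)\to\Phi(A,B)$.
\end{proposition}

\begin{proof}
By \eqref{eq:lsc} and Propositions~\ref{prop:upper} and~\ref{prop:convJ}, $\Phi(A,B)<\infty$. Put $D(s,t):=\|P(s)P(t)^\perp\|_2$, and define $D_k$ likewise. It suffices to show
\begin{equation}\label{eq:HSgoal}
\limsup_kD_k(0,1)\le D(0,1).
\end{equation}
Indeed, \eqref{eq:HSgoal} and strong convergence give $P_kQ_k^\perp\to PQ^\perp$ in $\cS^2$. Then $P_kQ_k^\perp P_k\to PQ^\perp P$ in $\cS^1$, and the determinants converge.

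We first prove an averaged version of \eqref{eq:HSgoal}. Define measures by
$$
\mu_s(X):=\tr\big(V\id_X(A+sV)\big),\qquad \nu_{s,t}(X\times Y):=\|\id_X(A+sV)\,V\,\id_Y(A+tV)\|_2^2 .
$$
Writing $V=V^{1/2}V^{1/2}$ shows that $\nu_{s,t}\le\mu_s\otimes\mu_t$. We use the double operator integral identity, cf.\ \cite{BS03},
\begin{equation}\label{eq:DOI}
D(s,t)^2=(t-s)^2\int_{I\times I^c}\frac{\dd\nu_{s,t}(x,y)}{(y-x)^2}.
\end{equation}
To see it, let $X\subset I$ and $Y\subset I^c$ be compact. Then $\id_X(A+sV)\id_Y(A+tV)$ is the unique solution $Z$, acting between the corresponding spectral subspaces, of
$$
Z(A+tV)-(A+sV)Z=(t-s)\,\id_X(A+sV)V\id_Y(A+tV).
$$
Apply the spectral theorem to the commuting left and right multiplications on $\cS^2$, and let $X$ and $Y$ exhaust $I$ and $I^c$.

Split the integral \eqref{eq:DOI} for $D_k^2$ at $|x-y|=\eta$. By \eqref{eq:BS}, the part over $|x-y|\le\eta$ has integral at most $J^\eta(\xi_k)$ over $(s,t)\in[0,1]^2$. The other part is bounded by $(\tr V)^2/\eta^2$. For regular $s$ and $t$ its upper limit is at most $D(s,t)^2$. This is because $\nu_{k,s,t}\to\nu_{s,t}$ weakly, and $\nu_{s,t}$ does not charge $\partial I\times\R$ or $\R\times\partial I$. Fatou's lemma and \eqref{eq:UI} give
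\begin{equation}\label{eq:avg}
\limsup_k\int_0^h\!\int_{1-h}^1D_k(s,t)^2\dd t\dd s\le\int_0^h\!\int_{1-h}^1D(s,t)^2\dd t\dd s,\qquad 0<h<1 .
\end{equation}

Next, let $0\le s\le s'\le1$ with $s'-s\le h$. The pair $A_k+sV_k$, $A_k+s'V_k$ is admissible. Its spectral shift function $\zeta$ satisfies $\zeta\le\xi_k$ and $\int\zeta\le h\tr V$. By Proposition~\ref{prop:upper},
$$
\|P_k(s)-P_k(s')\|_2^2\le2J(\zeta,\zeta)\le2J^\eta(\xi_k)+2(h\tr V)^2/\eta^2 .
$$
Hence, by \eqref{eq:UI},
$$
\omega(h):=\limsup_k\sup_{|s-s'|\le h}\|P_k(s)-P_k(s')\|_2\to0\qquad(h\downarrow0).
$$
By Fatou's lemma, also $\|P(s)-P(s')\|_2\le\omega(h)$ for regular $s,s'$ with $|s-s'|\le h$. We have
$$
|D(s,t)-D(0,1)|\le\|P(s)-P(0)\|_2+\|P(t)-P(1)\|_2,
$$
and likewise for $D_k$. Thus \eqref{eq:avg} implies $\limsup_kD_k(0,1)\le D(0,1)+4\omega(h)$. Letting $h\downarrow0$ proves \eqref{eq:HSgoal}.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main}, \ref{thm:sharp} and~\ref{thm:fermi}}

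\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $\rank V\le r<\infty$. Then $\xi\le r\xi^{(1)}$, so $J(\xi,\xi)<\infty$. For the sequence of Proposition~\ref{prop:approx}, Propositions~\ref{prop:upper} and~\ref{prop:lower} give
$$
J^r_-(\xi_k)\le\Phi(A_k,B_k)\le J_+(\xi_k).
$$
Both \eqref{eq:upper} and \eqref{eq:lower} now follow from Propositions~\ref{prop:convJ} and~\ref{prop:convPhi}.

For general $V$, choose operators $0\le V_k\le V$ of finite rank with $V_k\to V$ in $\cS^1$. Almost every coupling constant is regular. After multiplying $V_k$ by suitable numbers $t_k\uparrow1$, we may thus assume that $A+V_k$ has no eigenvalue in $\partial I$. Since $\xi_k\le\xi$, the first part gives $\Phi(A,A+V_k)\le J_+(\xi_k)\le J_+(\xi)$. Now apply \eqref{eq:lsc}.
\end{proof}

The next two proofs use the following model. For $\theta\in L^1(\R)$ with $0\le\theta\le1$ there are finite positive measures $\mu_\theta$ and $\nu_\theta$ such that
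$$
F_\theta(z):=\exp\int\frac{\theta(x)}{x-z}\dd x=1+\int\frac{\dd\mu_\theta(x)}{x-z},\qquad \frac1{F_\theta(z)}=1-\int\frac{\dd\nu_\theta(x)}{x-z},
$$
see \cite{AD}. Let $A_\theta$ be multiplication by $x$ on $L^2(\mu_\theta)$ and let $B_\theta:=A_\theta+|1\ra\la1|$. This pair has spectral shift function $\theta$. The vector $1$ is cyclic for both operators, with spectral measures $\mu_\theta$ and $\nu_\theta$.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
By Theorem~\ref{thm:main}, we only have to show that all the stated values occur. Let $0\le\theta\le\xi^{(1)}$. For $E\in\partial I$, the assumption on $\xi$ gives $\arg F_\theta(E+i\delta)=\cP_{E,\delta}(\theta)\to0$. An atom of $\mu_\theta$ or $\nu_\theta$ at $E$ would make this limit $\pi/2$. So Theorem~\ref{thm:main} applies, and $\Phi(A_\theta,B_\theta)=J(\theta,\theta)$.

Both $\Phi$ and the spectral shift function are additive under orthogonal sums. Let $\tau\in[0,1]$. If $\xi\le r$, take the sum of the $r$ pairs belonging to
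$$
\theta_n:=\xi^{(n)}1_I+\big(\tau\xi^{(n)}+(1-\tau)\xi^{(r+1-n)}\big)1_{I^c},\qquad 1\le n\le r .
$$
It has spectral shift function $\xi$, and $\Phi=\tau J_+(\xi)+(1-\tau)J^r_-(\xi)$. If the rank is unrestricted, use all the functions $\xi^{(n)}(1_I+\tau1_{I^c})$ and $(1-\tau)\xi^{(n)}1_{I^c}$ with $n\ge1$. The perturbation then has trace $\int\xi$, and $\Phi=\tau J_+(\xi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fermi}]
By Theorem~\ref{thm:main}, it suffices to show that $\Phi(A,B)<\infty$ implies $J(\xi,\xi)<\infty$. Restricting to the cyclic subspace, we may assume $(A,B)=(A_\xi,B_\xi)$. In the spectral representations of $A$ and $B$, the operator $PQ^\perp$ is the integral operator from $L^2(I^c,\nu_\xi)$ to $L^2(I,\mu_\xi)$ with kernel $(y-x)^{-1}$, see \cite[Thm.~2.1]{LT}. Replacing the two measures by smaller ones amounts to multiplying this operator by contractions on both sides. This cannot increase its singular values, and so it cannot increase $\Phi$.

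Let $\theta:=\xi1_{\{|x-E|>\delta\}}$. Then $F_\xi=gF_\theta$, where $g(z):=\exp\int_{E-\delta}^{E+\delta}\xi(x)(x-z)^{-1}\dd x$. The function $g$ is analytic off $[E-\delta,E+\delta]$. It satisfies $g\ge1$ to the left of this interval and $0<g\le1$ to the right. By Stieltjes inversion, $\mathrm d\mu_\xi=g\dd\mu_\theta$ on the left and $\mathrm d\nu_\xi=g^{-1}\dd\nu_\theta$ on the right.

Since $F_\theta$ is analytic and positive on $(E-\delta,E+\delta)$, neither $\mu_\theta$ nor $\nu_\theta$ charges this interval. Positivity also excludes an atom of $\mu_\theta$ at $E-\delta$ and an atom of $\nu_\theta$ at $E+\delta$. Hence $\mu_\theta\le\mu_\xi$ on $I$ and $\nu_\theta\le\nu_\xi$ on $I^c$. Therefore
$$
J(\theta,\theta)=\Phi(A_\theta,B_\theta)\le\Phi(A,B).
$$
Let $\delta\downarrow0$ and use monotone convergence.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:subspace}}\label{sec:pfsubspace}

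Put $v:=\|V\|/\delta<1/2$, $P:=\id_\Sigma(A)$ and $Q:=\id_{\widetilde\Sigma}(A+V)$. As in the $\sin2\Theta$ theorems of Davis and Kahan \cite{DK} and of Seelmann \cite{Se14}, we work with the reflection $S:=2Q-\id$. Seelmann's theorem states that $2\|PQP^\perp\|\le\pi v$. We sharpen it to
\begin{equation}\label{eq:sin2}
2\|PQP^\perp\|\le\sin(\pi v).
\end{equation}

\begin{proof}[Proof of \eqref{eq:sin2}]
Let $n$ be a positive integer and put $H:=\lfloor nA/\delta\rfloor$. This operator has integer spectrum. By \eqref{eq:sep}, the spectra of its parts in $\ran P$ and $\ran P^\perp$ are at distance at least $n$. We have $n(A+V)/\delta=H+W$ with $\|W\|\le nv+1$. Since $S$ commutes with $H+W$, it preserves the domain of $H$, and $[H,S]=[S,W]$ there. The unitary operators $S(t):=e^{itH}Se^{-itH}$ are therefore Lipschitz continuous in $t$ with constant $\ell:=2(nv+1)$.

Take unit vectors $u\in\ran P$ and $w\in\ran P^\perp$, and set
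$$
g(t):=\re\la u,S(t)w\ra .
$$
This function is $2\pi$-periodic. Expanding $u$ and $w$ in eigenvectors of $H$ shows that $g$ is orthogonal to all trigonometric polynomials of degree less than $n$. Moreover, $\arccos g(t)$ is the geodesic distance from $u$ to $S(t)w$ on the unit sphere of $\cH$. Hence $\arcsin g$ is Lipschitz continuous with constant $\ell$. Lemma~\ref{lem:bohr} in the appendix yields
$$
|\arcsin g(0)|\le\frac{\pi\ell}{2n}=\pi v+\frac\pi n .
$$
The number $g(0)=2\re\la u,Qw\ra$ does not depend on $n$. Let $n\to\infty$ and take the supremum over $u$ and $w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:subspace}]
For $t\in[0,1]$ put $Q_t:=\id_{\widetilde\Sigma}(A+tV)$. The spectra of all the operators $A+tV$ lie in the closed $\|V\|$-neighbourhoods of $\Sigma$ and $\sigma(A)\setminus\Sigma$, which are a positive distance apart. By \cite{BDM}, there is a universal constant $c$ with
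$$
\dist(X,Y)\,\|\id_X(C)\id_Y(C')\|\le c\,\|C-C'\|
$$
for self-adjoint $C,C'$ and Borel sets $X,Y$. Hence $t\mapsto Q_t$ is norm continuous; see also \cite[Thm.~3.5]{AM}.

Let $X_t:=PQ_t^\perp P$ and $\lambda_t:=\|X_t\|\in\sigma(X_t)$. Since $X_t-X_t^2=PQ_tP^\perp Q_tP$, inequality \eqref{eq:sin2} for $tV$ gives
$$
4\lambda_t(1-\lambda_t)\le\sin^2(\pi v)<1 .
$$
Thus $\lambda_t\ne1/2$ for all $t$. As $\lambda_t$ is continuous and $\lambda_0=0$, we get $\lambda_1<1/2$, and then $\lambda_1\le\sin^2(\pi v/2)$. The same argument applies to $P^\perp Q_tP^\perp$. Since $(P-Q)^2$ is the orthogonal sum of $PQ^\perp P$ and $P^\perp QP^\perp$, this proves \eqref{eq:subspace}.

For sharpness, let $A:=-i\,\mathrm d/\mathrm dx$ on $L^2(\R/2\pi\mathbb Z)$ and $\Sigma:=2\mathbb Z$, so that $\delta=1$. Then $P=(\id+U)/2$, where $U$ is translation by $\pi$. Put $\alpha(x):=v\arcsin(\sin x)$, and let $V$ be multiplication by $\alpha'$. Then $\|V\|=v$ and $A+V=e^{-i\alpha}Ae^{i\alpha}$. Since $\alpha(x+\pi)=-\alpha(x)$, we have $Q=e^{-i\alpha}Pe^{i\alpha}=(\id+e^{-2i\alpha}U)/2$. Consequently
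$$
\|P-Q\|=\max_x|\sin\alpha(x)|=\sin(\pi v/2).
$$
\end{proof}

\appendix
\section{A nonlinear form of Bohr's inequality}

If the orthogonality below is assumed for $\phi$ instead of $\sin\phi$, the conclusion is the classical inequality of H.~Bohr, see \cite{H}. Our proof follows the classical method of comparing with the extremal function and counting sign changes, as in the Sturm--Hurwitz theorem.

\begin{lemma}\label{lem:bohr}
Let $\phi:\R\to[-\pi/2,\pi/2]$ be $2\pi$-periodic and Lipschitz continuous with constant $\ell$. Suppose that $\sin\phi$ is orthogonal to all trigonometric polynomials of degree less than $n$. Then $\max|\phi|\le\pi\ell/(2n)$.
\end{lemma}

\begin{proof}
Suppose that $m:=\max|\phi|>\pi\ell/(2n)$. After a translation and a change of sign, $\phi(0)=m$. Let $\phi_0$ be the piecewise linear function with nodes $\phi_0(k\pi/n)=(-1)^km$, $k\in\mathbb Z$. Its slopes have modulus $2mn/\pi>\ell$. Since $\phi_0(t+\pi/n)=-\phi_0(t)$, the function $\sin\phi_0$ is also orthogonal to all trigonometric polynomials of degree less than $n$.

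On $[k\pi/n,(k+1)\pi/n]$, the function $(-1)^k(\phi_0-\phi)$ decreases strictly from a non-negative to a non-positive value. So it has exactly one zero $t_k$ there, and
$$
0=t_0\le t_1\le\dots\le t_{2n-1}=2\pi .
$$
On $(t_k,t_{k+1})$, the function $\phi_0-\phi$ has sign $(-1)^{k+1}$. The same holds for $\sin\phi_0-\sin\phi$, because the sine is strictly increasing on $[-\pi/2,\pi/2]$. The function
$$
p(t):=\prod_{k=1}^{2n-2}\sin\frac{t-t_k}2
$$
is a trigonometric polynomial of degree $n-1$ and has sign $(-1)^k$ on $(t_k,t_{k+1})$. Hence $\int_0^{2\pi}(\sin\phi_0-\sin\phi)\,p\dd t<0$, which contradicts the orthogonality.
\end{proof}

\end{document}
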